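\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\RHom}{\operatorname{RHom}\nolimits}
\newcommand{\REnd}{\operatorname{REnd}\nolimits}
\newcommand{\RG}{\operatorname{R\Gamma}\nolimits}
\newcommand{\Ker}{\operatorname{Ker}\nolimits}
\newcommand{\rad}{\operatorname{rad}\nolimits}
\newcommand{\Perf}{\operatorname{Perf}\nolimits}
\newcommand{\coh}{\operatorname{coh}\nolimits}
\newcommand{\Gal}{\operatorname{Gal}\nolimits}
\newcommand{\Loc}{\operatorname{Loc}\nolimits}
\newcommand{\cEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\cHom}{\mathcal{H}\mathit{om}}

\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\PP}{\mathbb{P}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
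\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Resolutions of coherent algebras]{Categorical resolutions of coherent algebras and projective stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every coherent sheaf of algebras on a projective scheme in characteristic zero has a smooth and proper categorical resolution. In fact, its perfect complexes embed in the derived category of a smooth projective scheme. We also obtain resolutions for projective Deligne--Mumford stacks, and for coherent algebras on quasi-projective schemes.
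\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

A categorical resolution embeds the derived category of a singular space in a smooth category. The oldest construction of this kind is due to Auslander. He showed in \cite{Auslander} that for a finite dimensional algebra $\La$, the endomorphism ring of the direct sum of the modules $\La/\rad^i \La$ has finite global dimension. Since $\La$ is one of the summands, the perfect complexes over $\La$ form a full subcategory of the derived category of this ring.

The geometric theory is several decades younger (cf.\ \cite{Kuznetsov}, \cite{Lunts}). Its basic existence theorem was proved by Kuznetsov and Lunts in \cite{KuznetsovLunts}: a separated scheme of finite type over a field of characteristic zero has a categorical resolution, and this is proper whenever the scheme is. The theorem was refined in \cite{Efimov1}, and given a second proof in \cite{DeDeyn}. Properness is the hard part. Bounded derived categories of schemes, and of algebras finite over a finitely generated center, are already smooth (cf.\ \cite{Lunts}, \cite{ElaginLuntsSchnurer}), but they are not proper in the presence of singularities. Nor is the theorem formal, for Efimov constructed in \cite{Efimov2} a proper dg algebra which embeds in no smooth and proper dg category.

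These results raise the question whether every \emph{coherent sheaf of algebras} on a projective scheme has a smooth and proper resolution. This class contains the two cases above, together with orders, sheaves of Clifford algebras, and Azumaya algebras on singular varieties. Resolutions of noncommutative curves were constructed by Burban, Drozd and Gavran in \cite{BurbanDrozdGavran}. In dimension zero, Auslander's theorem was extended to dg algebras in \cite{Orlov3} and \cite{RaedscheldersStevenson}. To our knowledge, the question has remained open for noncommutative algebras in dimension two and higher. The proof in \cite{KuznetsovLunts} starts from a sequence of blow-ups which makes the reduced scheme smooth, and such a sequence does not remove the singularities of an order.

In this paper, we answer the question in every dimension. Let $k$ be a field of characteristic zero, $X$ a projective $k$-scheme, and $\cA$ a coherent sheaf of $\cO_X$-algebras. We show that there are a smooth projective scheme $Z$ and a fully faithful exact functor
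$$\Perf \cA \longrightarrow D^b(\coh Z).$$
No condition is imposed on the singularities, the center or the nilpotent ideals of $\cA$. The same holds for bounded coherent dg algebras concentrated in nonpositive degrees, and for coherent algebras on projective Deligne--Mumford stacks. When $X$ is only quasi-projective, we obtain a resolution which is the quotient of a smooth and proper category by a single object.

One step, the descent of smoothness, is adapted from \cite{BerghErdmann}. There, Bergh and Erdmann bound the representation dimension of a Hecke algebra or a group algebra by passing to a simpler algebra which it \emph{separably divides}. Over the simpler algebra they choose a generator which is stable under induction followed by restriction, and whose endomorphism ring has small global dimension. For us, the simpler algebra lives on a Galois alteration over which the simple factors of $\cA$ split. We perform Auslander's construction there, with a stable generator, and bring smoothness back by separable division. The result agrees with what we want outside a subscheme of smaller dimension.

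The form of Auslander's construction that we use, and the idea of correcting it by gluing along a thick subscheme, are both from \cite{KuznetsovLunts}. The main new step is to incorporate the gluing bimodule into a triangular algebra on that subscheme. This is again a coherent dg algebra, so we can resolve it by induction, and we never need to compare two resolutions.

\section{Comparing dg algebras}\label{seccomparing}

This section contains two results which pass information from one dg algebra to another. The first concerns smoothness, and the second the existence of a resolution. Throughout the paper, $k$ is a field of characteristic zero. Modules are right dg modules unless otherwise stated, and the zero algebra is allowed.

A dg $k$-algebra $\La$ is \emph{proper} if its total cohomology is finite dimensional, and \emph{smooth} if it is perfect as a bimodule over itself. Both properties depend only on the dg category $\Perf \La$ of perfect modules. If $Y$ is a smooth projective $k$-scheme and $F$ generates $\Perf Y$, then $\REnd_Y(F)$ is smooth and proper (cf.\ \cite{ToenVaquie}, \cite{Lunts}).

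Following \cite{BerghErdmann} and \cite{Linckelmann}, we say that $\La$ \emph{separably divides} a dg algebra $\Ga$ if there are bimodules ${_{\La}M}_{\Ga}$ and ${_{\Ga}N}_{\La}$, both perfect over $\La$, such that $\La$ is a direct summand of $M \otimes^{\mathbf{L}}_{\Ga} N$ in the derived category of $\La$-$\La$-bimodules. The following is the analogue for smoothness of \cite[Theorem 2.3]{BerghErdmann}.

\begin{theorem}\label{separably}
If $\La$ separably divides a smooth dg algebra $\Ga$, then $\La$ is smooth. In particular, if a finite group $G$ acts on a smooth and proper dg algebra $\Ga$, then the skew group algebra $\Ga \rtimes G$ is smooth and proper.
\end{theorem}

\begin{proof}
The functor $M \otimes^{\mathbf{L}}_{\Ga} - \otimes^{\mathbf{L}}_{\Ga} N$ takes the free bimodule $\Ga \otimes_k \Ga$ to the perfect bimodule $M \otimes_k N$. It therefore preserves perfect bimodules. Thus $M \otimes^{\mathbf{L}}_{\Ga} N$ is perfect, and so is its summand $\La$.

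For $\La = \Ga \rtimes G$, take $M=N=\La$. This is free over $\Ga$ on both sides, and the multiplication map $\La \otimes_{\Ga} \La \to \La$ is split by the bimodule map
$$1 \mapsto \frac{1}{|G|} \sum_{g \in G} g \otimes g^{-1}.$$
Properness is clear.
\end{proof}

We also need a known criterion for smoothness. A triangular dg algebra is smooth when its diagonal entries are smooth and its bimodule is perfect, by \cite[Theorem 3.24]{LuntsSchnurer}. Moreover, over a smooth dg algebra, every module with finite dimensional cohomology is perfect, by \cite[Lemma 2.8]{ToenVaquie}. Together with induction on $n$, these facts give the following.

\begin{lemma}\label{gluing}
Let $\La$ be a proper dg algebra, and suppose that $\Perf \La$ is generated by objects $\Delta_1, \dots, \Delta_n$ such that:
\begin{enumerate}
\item $\RHom_{\La}(\Delta_j, \Delta_i)=0$ for $i>j$,
\item each $\REnd_{\La}(\Delta_j)$ is smooth.
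\end{enumerate}
Then $\La$ is smooth.
\end{lemma}

Call a dg algebra $\La$ \emph{resolvable} if it is quasi-isomorphic to $\REnd_E(Q)$ for some smooth and proper dg algebra $E$ and some perfect $E$-module $Q$. We can then choose $Q$ to be a cofibrant $\La$-$E$-bimodule for which the map $\La \to \End_E(Q)$ is a quasi-isomorphism. The functor $- \otimes_{\La} Q$ embeds $\Perf \La$ in $\Perf E$. Consequently, the derived endomorphism algebra of every perfect $\La$-module is resolvable, with the same $E$.

The second comparison result says that a diagonal entry of a resolvable triangular algebra may be replaced by any smooth and proper algebra mapping to it.

\begin{theorem}\label{triangular}
Let $C \to \overline{C}$ be a homomorphism of dg algebras, $D$ a dg algebra, and $M$ a $D$-$\overline{C}$-bimodule. Put
$$T = \begin{pmatrix} D & M \\ 0 & \overline{C} \end{pmatrix}, \qquad U = \begin{pmatrix} D & M \\ 0 & C \end{pmatrix}.$$
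If $C$ is smooth and proper, and $T$ is resolvable, then $U$ is resolvable.
\end{theorem}

\begin{proof}
Choose $E$ and a $T$-$E$-bimodule $Q$ as above. The diagonal idempotents of $T$ decompose $Q$ as $Q_1 \oplus Q_2$, where $Q_1$ is a left $D$-module and $Q_2$ is a left $\overline{C}$-module. The maps
$$D \to \End_E(Q_1), \qquad M \to \Hom_E(Q_2,Q_1)$$
are quasi-isomorphisms.

Define a dg category $\mathsf{E}$ with three objects $E$, $Q_1$ and $\ast$. The morphisms among the first two are the homomorphisms of $E$-modules. For $P \in \{E,Q_1\}$, put
$$\mathsf{E}(\ast,P) = \Hom_E(Q_2,P), \qquad \mathsf{E}(P,\ast)=0, \qquad \mathsf{E}(\ast,\ast)=C,$$
where $C$ acts on $Q_2$ through $\overline{C}$. All the morphism complexes have finite dimensional cohomology.

Every $E$-module $P$ defines an $\mathsf{E}$-module, whose values are $\Hom_E(-,P)$ evaluated at $E$, $Q_1$ and $Q_2$. This is a dg functor, and it takes $E$ and $Q_1$ to the corresponding representable modules. Since $Q_1$ is perfect over $E$, it follows that $\Perf \mathsf{E}$ is generated by the two objects $E$ and $\ast$. There are no morphisms from the first to the second, and their endomorphism algebras $E$ and $C$ are smooth. By Lemma \ref{gluing}, the category $\mathsf{E}$ is Morita equivalent to a smooth and proper dg algebra.

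Finally, the endomorphism algebra of $Q_1 \oplus \ast$ is
$$\begin{pmatrix} \End_E(Q_1) & \Hom_E(Q_2,Q_1) \\ 0 & C \end{pmatrix},$$
and the natural map from $U$ to this algebra is a quasi-isomorphism.
\end{proof}

We shall use the theorem in the following form. By an idempotent in a dg algebra we always mean one which is closed and of degree zero.

\begin{proposition}\label{square}
Let $C \to \overline{C}$ be a homomorphism of dg algebras, and $\epsilon \in C$ an idempotent. Suppose given a commutative square of dg algebras
$$\begin{array}{ccc}
B & \longrightarrow & \epsilon C \epsilon \\
\downarrow & & \downarrow \\
\overline{B} & \longrightarrow & \epsilon \overline{C} \epsilon
\end{array}$$
such that:
\begin{enumerate}
\item the associated sequence $0 \to B \to \overline{B} \oplus \epsilon C \epsilon \to \epsilon \overline{C} \epsilon \to 0$ is exact,
\item $C$ is smooth and proper,
\item $\begin{pmatrix} \overline{B} & \epsilon \overline{C} \\ 0 & \overline{C} \end{pmatrix}$ is resolvable.
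\end{enumerate}
Then $B$ is resolvable.
\end{proposition}

\begin{proof}
By Theorem \ref{triangular}, the algebra
$$U = \begin{pmatrix} \overline{B} & \epsilon \overline{C} \\ 0 & C \end{pmatrix}$$
is resolvable. Let $P_1$ and $P_2$ be the summands of $U$ generated by the idempotents $1 \in \overline{B}$ and $\epsilon \in C$, respectively. Their endomorphism algebras are $\overline{B}$ and $\epsilon C \epsilon$, and
$$\Hom_U(P_2,P_1) = \epsilon \overline{C} \epsilon, \qquad \Hom_U(P_1,P_2)=0.$$
Let $P$ be the cone of the map $P_2 \to P_1$ given by $\epsilon$. This map commutes with the left actions of $B$, so we obtain a homomorphism of dg algebras $B \to \End_U(P)$. As a complex, $\End_U(P)$ is the homotopy fiber of the difference map $\overline{B} \oplus \epsilon C \epsilon \to \epsilon \overline{C} \epsilon$. By (1), our homomorphism is a quasi-isomorphism. Since $P$ is a perfect $U$-module, the algebra $B$ is resolvable.
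\end{proof}

\section{Coherent algebras}\label{seccoherent}

We now collect the constructions with sheaves of algebras that we need. A \emph{coherent dg algebra} on a $k$-scheme $X$ of finite type is a bounded complex $\cA$ of coherent sheaves, concentrated in nonpositive degrees, with an associative and unital $\cO_X$-bilinear product satisfying the Leibniz rule. A coherent sheaf of $\cO_X$-algebras is an example.

We compute $\RG(X,-)$ with the Godement resolution and the Alexander--Whitney product. It is then an exact functor on complexes, it takes sheaves of dg algebras and bimodules to dg algebras and bimodules, and it is compatible with morphisms of schemes. If $X$ is projective, then $\RG(X,\cA)$ is proper. If $f \colon X \to X'$ is finite, then $f_*\cA$ is a coherent dg algebra, and $\RG(X',f_*\cA)$ is quasi-isomorphic to $\RG(X,\cA)$. When a finite group $G$ acts on $X$ and $\cF$ is an equivariant complex, we write $\RG^G(\cF)$ for the invariants of $\RG(X,\cF)$. This functor is also exact.

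The first lemma converts a condition on the support of the cohomology into one on the support of the terms.

\begin{lemma}\label{support}
Let $\cB$ be a coherent dg algebra on $X$, whose cohomology is supported on the zero locus of an ideal sheaf $\cI$. Then there is an acyclic dg ideal $\mathfrak{a} \subseteq \cB$ with
$$\cI^N \cB \subseteq \mathfrak{a} \subseteq \cI \cB$$
for some $N$. If $\cB$ and $\cI$ are equivariant for a group action, then so is $\mathfrak{a}$.
\end{lemma}

\begin{proof}
A power of $\cI$ multiplies the cycles of $\cB$ into the boundaries. By the Artin--Rees lemma, there is therefore an integer $c \ge 1$ such that
$$\Ker d \cap \cI^{r+c}\cB^i \subseteq d(\cI^r \cB^{i-1})$$
for all $i$ and all $r \ge 0$. Suppose that $\cB$ lies in degrees $-m, \dots, 0$, and put $\cF^i = \cI^{(m+1+i)c}\cB^i$ in these degrees. Since $\cB$ has no terms of positive degree, $\cF$ is a graded ideal. By the Leibniz rule,
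$$\mathfrak{a} = \{ x \in \cF \mid dx \in \cF \}$$
is a dg ideal. By the choice of $c$, a cycle in $\cF^i$ is locally of the form $dy$ with $y \in \cF^{i-1}$, and such a section $y$ belongs to $\mathfrak{a}$. Hence $\mathfrak{a}$ is acyclic. The inclusions hold with $N=(m+1)c$, and the last claim is clear from the construction.
\end{proof}

Let $W = \PP^d_k$, with function field $K$. By a \emph{Galois alteration} of $W$ we mean a smooth irreducible projective $k$-scheme $Y$, an action of a finite group $G$ on $Y$, and an invariant surjective morphism $\pi \colon Y \to W$ with $k(Y)^G=K$. The action need not be faithful. The quotient $Y/G$ is birational to $W$, and it has rational singularities by \cite[Proposition 5.15]{KollarMori}. Therefore $(\mathrm{R}\pi_*\cO_Y)^G \simeq \cO_W$, and the projection formula gives
\begin{equation*}\label{vanishing}
\RG^G(\pi^*\cO(-j)) \simeq \RG(W,\cO(-j)) \tag{$\dagger$}
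\end{equation*}
for all $j$.

The next result shows that nothing is lost by passing to a Galois alteration. Here $\pi^*\cA$ denotes the termwise pullback, and $\cB$ is a model for the derived one.

\begin{proposition}\label{pullback}
Let $\cA$ be a coherent dg algebra on $W$, and $\pi \colon Y \to W$ a Galois alteration with group $G$. Then there is an equivariant coherent dg algebra $\cB$ on $Y$ such that:
\begin{enumerate}
\item the dg algebras $\RG(W,\cA)$ and $\RG^G(\cB)$ are quasi-isomorphic,
\item there is an equivariant surjection of dg algebras $\cB \to \pi^*\cA$ with nilpotent kernel.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p$ and $q$ be the projections from $W \times Y$ to $W$ and $Y$, and let $\cI$ be the ideal of the graph of $\pi$. Pull back Beilinson's Koszul resolution of the diagonal \cite{Beilinson} along $1 \times \pi$. We obtain an equivariant commutative dg algebra $\cK$ on $W \times Y$ with terms
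$$\cK^{-j} = \Omega^j_W(j) \boxtimes \pi^*\cO(-j), \qquad 0 \le j \le d.$$
It is the Koszul complex of a section whose zero scheme is the graph. In particular, it is locally contractible outside the graph, and it maps onto $\cO_{W \times Y}/\cI$.

Put $\widetilde{\cB} = p^*\cA \otimes \cK$. This has a finite filtration by subcomplexes, beginning with $p^*\cA$, whose other factors are shifts of
$$(\cA \otimes \Omega^j_W(j)) \boxtimes \pi^*\cO(-j), \qquad 1 \le j \le d.$$
By the K\"unneth formula and \eqref{vanishing}, the functor $\RG^G$ takes these factors to acyclic complexes, and $\RG(W,\cA) \to \RG^G(p^*\cA)$ is a quasi-isomorphism. Hence the homomorphism $\RG(W,\cA) \to \RG^G(\widetilde{\cB})$ is a quasi-isomorphism.

The cohomology of $\widetilde{\cB}$ is supported on the graph. Let $\mathfrak{a}$ be the ideal provided by Lemma \ref{support}. The quotient $\widetilde{\cB}/\mathfrak{a}$ lives on an infinitesimal neighborhood of the graph, which is finite over $Y$. Thus $\cB = q_*(\widetilde{\cB}/\mathfrak{a})$ is an equivariant coherent dg algebra satisfying (1).

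The map $\cK \to \cO_{W \times Y}/\cI$ induces a surjection from $\widetilde{\cB}$ to $\pi^*\cA$, viewed on the graph. Its kernel is generated by $\cI$ and the negative part of $\cK$. This kernel contains $\mathfrak{a}$ and is nilpotent modulo $\mathfrak{a}$, which proves (2).
\end{proof}

Suppose that a finite group $G$ acts on a smooth irreducible projective scheme $Y$. Let $\cV = \bigoplus_{i \in \Theta}\cV_i$ be an equivariant vector bundle, decomposed into nonzero summands which are permuted by $G$. We call the equivariant algebra
$$\cS = \prod_{i \in \Theta} \cEnd(\cV_i)$$
a \emph{split} algebra. The last result of this section applies Auslander's construction, in the form of \cite[Section 5]{KuznetsovLunts}, to a nilpotent extension of a split algebra.

\begin{proposition}\label{auslander}
Let $\cR$ be an equivariant coherent dg algebra on $Y$, and $\cJ$ a $G$-stable nilpotent dg ideal. Suppose there is an equivariant quasi-isomorphism of dg algebras from $\cR/\cJ$ to a split algebra $\cS$. Then there are an equivariant coherent dg algebra $\cC$ and an invariant idempotent global section $\epsilon$ of $\cC$ such that:
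\begin{enumerate}
\item $\epsilon \cC \epsilon = \cR$,
\item $\RG^G(\cC)$ is smooth and proper.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin by choosing a stable generator. Let $\cL$ be an equivariant very ample line bundle on $Y$, and put
$$\cP_0 = \cO_Y \oplus \cL \oplus \cdots \oplus \cL^{\dim Y}, \qquad \cP = kG \otimes_k \cP_0.$$
By \cite[Theorem 4]{Orlov1}, the bundle $\cP_0$ generates $\Perf Y$. So does each $\cV_i \otimes \cP_0$, since tensoring with a nonzero vector bundle takes no nonzero complex to zero. The dg algebra
$$\Ga = \RG(Y, \cS \otimes \cEnd(\cP_0)) \simeq \prod_{i \in \Theta} \REnd_Y(\cV_i \otimes \cP_0)$$
is therefore smooth and proper. Put $C_0 = \RG^G(\cR/\cJ \otimes \cEnd(\cP))$. Then
$$C_0 \simeq (\Ga \otimes_k \End_k(kG))^G \simeq \Ga \rtimes G,$$
and so $C_0$ is smooth by Theorem \ref{separably}.

Choose $n \ge 1$ with $\cJ^n=0$, and put $\cJ^r = \cR$ for $r \le 0$. Let $\cC$ be the algebra of $n \times n$ matrices with entries
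$$\cC_{ij} = (\cJ^{j-i}/\cJ^{n+1-i}) \otimes \cEnd(\cP).$$
The product is well defined because $\cJ^r\cJ^s \subseteq \cJ^{r+s}$ for all integers $r,s$. We have $\cC_{11} = \cR \otimes \cEnd(\cP)$, and $\cO_Y$ is an equivariant summand of $\cP$. The projection onto this summand is an idempotent $\epsilon$ satisfying (1).

The algebra $C = \RG^G(\cC)$ is proper. Denote its entries by $C_{ij}$ and its diagonal idempotents by $e_j$. Put $P_j = e_jC$ and $P_{n+1}=0$, so that $\Hom_C(P_j,P_i)=C_{ij}$. For $j<n$, the section $1$ of $\cC_{j+1,j}$ defines a map $P_j \to P_{j+1}$. Define objects $\Delta_j$ by triangles
$$\Delta_j \to P_j \to P_{j+1} \to \Delta_j[1], \qquad 1 \le j \le n.$$
These objects generate $\Perf C$. The induced map $C_{i,j+1} \to C_{ij}$, where $C_{i,n+1}=0$, comes from the inclusion $\cJ^{j+1-i} \subseteq \cJ^{j-i}$. Consequently
$$\RHom_C(\Delta_j,P_i) \simeq \RG^G \bigl( \cJ^{j-i}/\cJ^{j-i+1} \otimes \cEnd(\cP) \bigr).$$
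This vanishes for $i>j$. It follows that $\RHom_C(\Delta_j,\Delta_i)=0$ for $i>j$, and that
$$\REnd_C(\Delta_j) \simeq \RHom_C(\Delta_j,P_j) \simeq C_0$$
as complexes.

The last identification respects the products. To see this, put $e = e_j+e_{j+1}$, with $e_{n+1}=0$. Since $\Delta_j$ is built from $P_j$ and $P_{j+1}$, its endomorphisms may be computed over $eCe$. There is a homomorphism of dg algebras $eCe \to C_0$ which reduces the entry $C_{jj}$ modulo $\cJ$ and kills the other entries. Extension of scalars takes $P_{j+1}$ to zero, and takes both $P_j$ and $\Delta_j$ to $C_0$. The resulting homomorphism $\REnd_C(\Delta_j) \to C_0$ is the quasi-isomorphism above. Lemma \ref{gluing} now shows that $C$ is smooth.
\end{proof}

\section{Projective schemes}\label{secmain}

Let $\cA$ be a coherent dg algebra on a quasi-projective $k$-scheme $X$. We denote by $D(\cA)$ the derived category of sheaves of dg $\cA$-modules with quasi-coherent cohomology, and by $\Perf \cA$ its subcategory of compact objects. As in \cite{KuznetsovLunts}, a \emph{categorical resolution} of $\cA$ consists of a smooth dg algeb$\mathrm{r}$a $E$ and an adjoint pair of exact functors
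$$\rho^* \colon D(\cA) \to D(E), \qquad \rho_* \colon D(E) \to D(\cA)$$
satisfying the following conditions:
\begin{enumerate}
\item the unit $1 \to \rho_*\rho^*$ is an isomorphism,
\item both functors commute with direct sums,
\item $\rho_*$ takes perfect modules to complexes with bounded coherent cohomology.
\end{enumerate}
The resolution is \emph{proper} if $E$ is proper.

Two lemmas connect an arbitrary coherent dg algebra with the situation of Proposition \ref{auslander}. In both, $\cA$ is a coherent dg algebra on $W=\PP^d_k$, and $A$ is its stalk at the generic point. This is a finite dimensional dg algebra over $K=k(W)$. We put $S = A^0/\rad A^0$, which is a separable $K$-algebra.

\begin{lemma}\label{splitting}
There are a Galois alteration $\pi \colon Y \to W$ with function field $L$, and a split algebra $\cS$ on $Y$, such that:
\begin{enumerate}
\item the generic stalk of $\cS$ is equivariantly isomorphic to $S \otimes_K L$,
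\item the image of $\pi^*\cA^0$ in $S \otimes_K L$ is contained in $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_0$ be a finite Galois extension of $K$ which splits $S$. Let $U = \bigoplus_{i \in \Theta} U_i$ be the direct sum of the simple left $S \otimes_K L_0$-modules, one from each isomorphism class. Put $n_i = \dim_{L_0} U_i$, and fix a nonzero element $\omega_i \in \bigwedge^{n_i}U_i$.

Twisting by $\sigma \in \Gal(L_0/K)$ permutes the simple modules. There is therefore a $\sigma$-semilinear bijection $\phi_{\sigma}$ of $U$ which commutes with $S$. It permutes the summands, and takes $\omega_i$ to $c_{\sigma,i}\,\omega_{\sigma i}$ for some scalar $c_{\sigma,i}$. Let $L$ be a finite Galois extension of $K$ containing $L_0$ and an $n_i$th root of every $c_{\sigma,i}$. Put $V_i = U_i \otimes_{L_0} L$ and $V = \bigoplus V_i$.

Let $G$ be the group of pairs $(\sigma,\phi)$, where $\sigma \in \Gal(L/K)$ and $\phi$ is a $\sigma$-semilinear bijection of $V$ which commutes with $S$ and permutes the elements $\omega_i$. By extending the maps $\phi_{\sigma}$ to $V$ and rescaling them on each summand, we see that $G \to \Gal(L/K)$ is surjective. An element of the kernel acts on each $V_i$ as an $n_i$th root of unity, hence $G$ is finite. The isomorphism
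$$S \otimes_K L \simeq \prod_{i \in \Theta} \End_L(V_i)$$
is equivariant, since $G$ commutes with $S$.

Let $Y_0$ be the normalization of $W$ in $L$. For each $i$, choose a coherent subsheaf of the constant sheaf $V_i$ on $Y_0$ which spans $V_i$. Take the sum of all the $G$-translates of these subsheaves, and multiply it by $\cA^0$. The result is a coherent subsheaf $\cF = \bigoplus \cF_i$ of $V$, stable under both $G$ and $\cA^0$.

Consider the Grassmannian of locally free quotients of $\cF$ of rank $\dim_L V$. Let $Y_1$ be its component which dominates $Y_0$, with the reduced structure. Then $Y_1 \to Y_0$ is projective, birational and equivariant, and the pullback of $\cF$ is locally free modulo torsion. Let $Y \to Y_1$ be an equivariant projective resolution of singularities (cf.\ \cite[Chapter 3]{Kollar}), and let $\cV_i$ be the pullback of $\cF_i$ to $Y$, modulo torsion. Each $\cV_i$ is a vector bundle stable under $\pi^*\cA^0$, so we may take $\cS = \prod \cEnd(\cV_i)$.
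\end{proof}

The nilpotent ideal in the next proof is modeled on the internal radical of a finite dimensional dg algebra from \cite{Orlov3}.

\begin{lemma}\label{order}
Let $\pi \colon Y \to W$ be as in Lemma \ref{splitting}, and $\cB$ as in Proposition \ref{pullback}. Then there is an equivariant homomorphism $\varphi \colon \cB \to \cR$ of coherent dg algebras on $Y$ such that:
\begin{enumerate}
\item $\varphi$ is an isomorphism at the generic point,
\item $\cR$ satisfies the assumptions of Proposition \ref{auslander}.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $dA^{-1}$ in $S$ is an ideal $S'$. Let $\overline{A}$ be the dg algebra with $S'$ in degree $-1$ and $S$ in degree zero, whose differential is the inclusion. There is a surjection of dg algebras $A \to \overline{A}$, given in degree $-1$ by $d$ followed by reduction modulo $\rad A^0$. Its kernel is contained in $A^{<0} \oplus \rad A^0$, and is therefore nilpotent. Let $B$ be the generic stalk of $\cB$. By Proposition \ref{pullback}(2), we obtain an equivariant surjection
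$$\psi \colon B \to \overline{A} \otimes_K L$$
whose kernel $J$ satisfies $J^n=0$ for some $n \ge 1$.

The ideal $S' \otimes_K L$ is the product of a $G$-stable set of simple factors of $S \otimes_K L$. Write $\cS = \cS' \times \cS''$ accordingly, and let $\overline{\cR}$ be the dg subalgebra $(\cS' \hookrightarrow \cS)$ of the constant sheaf $\overline{A} \otimes_K L$. The projection from $\overline{\cR}$ to the split algebra $\cS''$ is a quasi-isomorphism. Moreover, the image of $\cB$ under $\psi$ lies in $\overline{\cR}$. In degree zero this is Lemma \ref{splitting}(2), and in degree $-1$ it follows by applying the differential.

Choose a coherent graded subsheaf of $\psi^{-1}(\overline{\cR})$ which contains the image of $\cB$ and maps onto $\overline{\cR}$. By adding its image under $d$ and then its $G$-translates, we obtain such a subsheaf $\cF$ which is stable under $d$ and $G$. Let $\cR$ be the subalgebra of the constant sheaf $B$ generated by $\cF$. It is an equivariant dg subalgebra with $\psi(\cR) = \overline{\cR}$.

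We claim that $\cR$ is coherent. The sheaf $\cN = J \cap (\cF + \cF\cF)$ is coherent, and $\cF\cF \subseteq \cF + \cN$ since $\psi(\cF\cF) \subseteq \psi(\cF)$. Also, $\cF$ contains $1$, and a product with $n$ factors from $\cN$ vanishes. Hence
$$\sum_{r=0}^{n-1} (\cF\cN)^r \cF$$
is closed under multiplication. This coherent sheaf is therefore equal to $\cR$.

The natural map $\varphi \colon \cB \to \cR$ satisfies (1). The ideal $\cJ = \cR \cap J$ is nilpotent, with $\cR/\cJ = \overline{\cR}$, which proves (2).
\end{proof}

Everything is now in place for the main results. The first is a statement about dg algebras, and it is the one which lends itself to induction.

\begin{theorem}\label{mainsections}
Let $X$ be a projective scheme over a field of characteristic zero, and $\cA$ a coherent dg algebra on $X$. Then $\RG(X,\cA)$ is resolvable.
\end{theorem}

\begin{proof}
We use induction on $d = \dim X$, beginning with the empty scheme, for which there is nothing to prove. Since $k$ is infinite, there is a finite morphism from $X$ to $W = \PP^d_k$. Replacing $\cA$ by its direct image, we may assume that $X=W$.

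Choose a Galois alteration $Y \to W$, with group $G$, as in Lemma \ref{splitting}. Let $\cB$, $\varphi \colon \cB \to \cR$ and $(\cC,\epsilon)$ be given by Proposition \ref{pullback}, Lemma \ref{order} and Proposition \ref{auslander}, respectively. We must show that $\RG^G(\cB)$ is resolvable.

Since $\varphi$ is generically an isomorphism, there is a nonzero $G$-stable ideal $\cI \subseteq \cO_Y$ which annihilates its kernel and cokernel. By the Artin--Rees lemma, we have $\cI^a\cB \cap \Ker \varphi = 0$ for some $a \ge 1$. Moreover, $\cI\cR \subseteq \varphi(\cB)$, and so $\cI^{a+1}\cR \subseteq \varphi(\cI^a\cB)$. The $G$-stable dg ideal
$$\mathfrak{c} = \cI^a\cB \cap \varphi^{-1}(\cI^{a+1}\cR)$$
therefore maps isomorphically onto $\cI^{a+1}\cR$. It also contains $\cI^{a+1}\cB$. Put
$$\overline{\cB} = \cB/\mathfrak{c}, \qquad \overline{\cC} = \cC/\cI^{a+1}\cC.$$
Then $\epsilon\overline{\cC}\epsilon = \cR/\cI^{a+1}\cR$, and $\varphi$ induces a homomorphism $\overline{\cB} \to \epsilon\overline{\cC}\epsilon$. By the property of $\mathfrak{c}$ just noted, the sequence
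\begin{equation*}\label{milnor}
0 \to \cB \to \overline{\cB} \oplus \epsilon\cC\epsilon \to \epsilon\overline{\cC}\epsilon \to 0 \tag{$\ddagger$}
\end{equation*}
is exact.

Now consider the triangular algebra
$$\cT = \begin{pmatrix} \overline{\cB} & \epsilon\overline{\cC} \\ 0 & \overline{\cC} \end{pmatrix}.$$
All its entries are annihilated by $\cI^{a+1}$. It is thus an equivariant coherent dg algebra on the closed subscheme $Y' \subset Y$ defined by this ideal. As $Y$ is irreducible of dimension $d$, the quotient $Y'/G$ is a projective scheme of dimension less than $d$. If $r \colon Y' \to Y'/G$ is the quotient map, then $(r_*\cT)^G$ is a coherent dg algebra, and
$$\RG^G(\cT) \simeq \RG \bigl( Y'/G,(r_*\cT)^G \bigr).$$
By the induction hypothesis, this dg algebra is resolvable.

We apply Proposition \ref{square} to the dg algebras obtained from $\cB$, $\overline{\cB}$, $\cC$ and $\overline{\cC}$ by the exact functor $\RG^G$. Assumption (1) follows from \eqref{milnor}, assumption (2) is Proposition \ref{auslander}(2), and we have just verified assumption (3). Hence $\RG^G(\cB)$ is resolvable.
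\end{proof}

The second main result follows by applying the first to the endomorphisms of a generator.

\begin{theorem}\label{mainresolution}
Every coherent dg algebra $\cA$ on a projective scheme $X$ over a field of characteristic zero has a proper categorical resolution. In particular, $\Perf \cA$ is a full subcategory of a smooth and proper dg category.
\end{theorem}

\begin{proof}
Choose a finite morphism $f \colon X \to \PP^d_k$, and put $\cP = \bigoplus_{i=0}^d f^*\cO(i)$. For $\cM \in D(\cA)$ we have
$$\RHom_{\cA}(\cP \otimes \cA, \cM) \simeq \bigoplus_{i=0}^d \RG(\PP^d_k,f_*\cM(-i)).$$
By \cite{Beilinson}, this vanishes only when $\cM=0$, and it has finite dimensional cohomology precisely when $\cM$ has bounded coherent cohomology. Thus $\cP \otimes \cA$ is a compact generator. By \cite{Keller}, it induces an equivalence $D(\cA) \simeq D(\La)$, where
$$\La = \RG(X,\cEnd(\cP) \otimes \cA).$$

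By Theorem \ref{mainsections}, there are a smooth and proper dg algebra $E$ and a $\La$-$E$-bimodule $Q$, perfect over $E$, with $\La \simeq \REnd_E(Q)$. Put
$$\rho^* = - \otimes^{\mathbf{L}}_{\La} Q, \qquad \rho_* = \RHom_E(Q,-).$$
Both functors commute with direct sums, since $Q$ is perfect. The unit is an isomorphism on $\La$, and therefore on all of $D(\La)$. Finally, since $E$ is proper, $\rho_*$ takes perfect modules to $\La$-modules with finite dimensional cohomology. These correspond to the objects of $D(\cA)$ with bounded coherent cohomology.
\end{proof}

We close the section with some comments on the proofs.

\begin{remarks}
(1) For $\cA = \cO_X$, Theorem \ref{mainresolution} is the projective case of \cite[Theorem 1.4]{KuznetsovLunts}. Even then, our induction leaves the commutative world, since the algebra $\cT$ is triangular. It also needs dg algebras, since an alteration is in general not flat.

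(2) For $d=0$, the subscheme $Y'$ is empty, and the argument reduces to Auslander's construction followed by Galois descent. We recover the resolutions of finite dimensional dg algebras in nonpositive degrees from \cite{Orlov3}.

(3) By Theorem \ref{mainsections}, the proper dg algebra without a resolution from \cite{Efimov2} is not quasi-isomorphic to $\RG(X,\cA)$ for any coherent dg algebra $\cA$ on a projective scheme $X$.

(4) Characteristic zero is used for equivariant resolution of singularities, for the separability of $S$, for \eqref{vanishing}, and for dividing by $|G|$. We do not know whether the theorems hold in positive characteristic.
\end{remarks}

\section{Geometric realizations, stacks and quasi-projective schemes}

In this last section, we sharpen Theorem \ref{mainresolution} and extend it in two directions. Call a smooth and proper dg category \emph{geometric} if it admits a fully faithful quasi-functor to $\Perf Z$ for some smooth projective $k$-scheme $Z$. We use two known results.

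\begin{lemma}\label{geometric}
\emph{(1)} \cite{BerghLuntsSchnurer} If a finite group $G$ acts on a smooth projective $k$-scheme $Y$, then $\Perf [Y/G]$ is geometric.

\emph{(2)} \cite[Theorem 4.15]{Orlov2} A proper pretriangulated dg category is geometric if it has a semiorthogonal decomposition into geometric components.
\end{lemma}

With these, our resolutions can be realized on schemes.

\begin{theorem}\label{realization}
Let $\cA$ be a coherent dg algebra on a projective $k$-scheme $X$. Then $\RG(X,\cA)$ is quasi-isomorphic to $\REnd_Z(F)$ for some smooth projective scheme $Z$ and some $F \in D^b(\coh Z)$. Moreover, there is a fully faithful exact functor from $\Perf \cA$ to the bounded derived category of a smooth projective scheme.
\end{theorem}

\begin{proof}
We check that the smooth and proper algebras in the proof of Theorem \ref{mainsections} have geometric categories of perfect modules. In the notation of Proposition \ref{auslander}, the bundles $\cV_i \otimes \cP$ form an equivariant bundle on the disjoint union $Y \times \Theta$. This bundle is induced from a generator of $\Perf(Y \times \Theta)$, so it generates $\Perf[(Y \times \Theta)/G]$. Its derived endomorphism algebra is $C_0$, hence $\Perf C_0$ is geometric by Lemma \ref{geometric}(1).

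The category $\Perf C$ in that proposition has a semiorthogonal decomposition into copies of $\Perf C_0$. Similarly, the category $\Perf \mathsf{E}$ in the proof of Theorem \ref{triangular} has one into $\Perf E$ and $\Perf C$. Proposition \ref{square} introduces no further smooth algebra. By Lemma \ref{geometric}(2) and induction, the first claim follows. For the second, apply the first to $\cEnd(\cP) \otimes \cA$, with $\cP$ as in the proof of Theorem \ref{mainresolution}.
\end{proof}

Next, let $\cX$ be a separated Deligne--Mumford stack of finite type over $k$, with coarse moduli space $p \colon \cX \to X$. A vector bundle $\cE$ on $\cX$ is a \emph{generating sheaf} if the map
$$p^*p_*\cHom(\cE,\cM) \otimes \cE \to \cM$$
is surjective for every quasi-coherent sheaf $\cM$ (cf.\ \cite{OlssonStarr}). The stack is \emph{projective} if it has a generating sheaf and $X$ is a projective scheme. For smooth $\cX$ and $\cA = \cO_{\cX}$, the following is proved in \cite{BerghLuntsSchnurer}.

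\begin{theorem}\label{stacks}
Let $\cX$ be a projective Deligne--Mumford stack over $k$, and $\cA$ a coherent sheaf of $\cO_{\cX}$-algebras. Then there is a fully faithful exact functor from $\Perf \cA$ to the bounded derived category of a smooth projective scheme.
\end{theorem}

\begin{proof}
Since $k$ has characteristic zero, the functor $p_*$ is exact on quasi-coherent sheaves. It also preserves coherence and direct sums. Hence $p_*\cHom(\cE,-)$ is exact, and it takes no nonzero sheaf to zero. With $\cP$ as in the proof of Theorem \ref{mainresolution}, it follows that $\cE \otimes p^*\cP \otimes \cA$ is a compact generator of $D(\cA)$. Its derived endomorphism algebra is
$$\RG \bigl( X, \cEnd(\cP) \otimes p_*(\cEnd(\cE) \otimes \cA) \bigr),$$
and Theorem \ref{realization} applies.
\end{proof}

Finally, we drop the assumption that $X$ is projective. A proper resolution is then not to be expected, but we can find one which has a smooth and proper compactification. We write $\Loc(N)$ for the localizing subcategory generated by an object $N$.

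\begin{theorem}\label{quasiprojective}
Let $\cA$ be a coherent dg algebra on a quasi-projective $k$-scheme $X$. Then $\cA$ has a categorical resolution whose category is $D(E)/\Loc(N)$, where $E$ is a smooth and proper dg algebra and $N$ is a perfect $E$-module.
\end{theorem}

\begin{proof}
Choose an open immersion $j \colon X \to \overline{X}$ into a projective scheme. After blowing up the boundary, we may assume that $X$ is the complement of an effective Cartier divisor $H$. Choose a coherent subcomplex $\cF \subseteq j_*\cA$ which restricts to $\cA$. Then $\cF\cF \subseteq \cF(nH)$ for some $n$. Consequently
$$\overline{\cA} = \cO_{\overline{X}} \cdot 1 + \cF(-nH)$$
is a coherent dg subalgebra of $j_*\cA$ which restricts to $\cA$. Let $(E,\rho^*,\rho_*)$ be a proper categorical resolution of $\overline{\cA}$, given by Theorem \ref{mainresolution}.

Let $P$ be a compact generator of $D(\overline{\cA})$, and $P'$ the cone of $P(-H) \to P$. An object $\cM$ is right orthogonal to all the shifts of $P'$ precisely when $\cM \to \cM(H)$ is an isomorphism, that is, when $\cM \simeq j_*j^*\cM$. Thus $j^*$ induces an equivalence
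$$D(\overline{\cA})/\Loc(P') \simeq D(\cA).$$

Put $N = \rho^*P'$. This module is perfect, and $\rho_*N \simeq P'$. Since $\rho^*$ and $\rho_*$ commute with direct sums, they take $\Loc(P')$ and $\Loc(N)$ into each other. They therefore induce an adjoint pair between $D(\cA)$ and $D(E)/\Loc(N)$, which again commutes with direct sums and has invertible unit.

By \cite{Neeman}, the image of $E$ is a compact generator of the quotient. Its image under the induced right adjoint is $j^*\rho_*E$, which has bounded coherent cohomology. The same then holds for all compact objects. Lastly, a localization of a smooth dg category is smooth by \cite[Section 3]{Efimov1}, so the quotient is the derived category of a smooth dg algebra.
\end{proof}

\end{document}
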